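\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\Two}{\mathrm{Two}}

\title{Slab percolation up to the critical point for disordered Ising and Potts models: a proof via stochastic comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the random-cluster model on $\Z^d$, $d\ge2$, with cluster weight $q\ge1$ and i.i.d.\ non-negative couplings. We prove that the disorder-averaged measure percolates in slabs throughout the supercritical phase. This settles a conjecture of Wouts, and is new even for the bond-diluted Ising model. The averaged measure has no Markov property. We replace it by a stochastic comparison between conditioning and changing the temperature, in the spirit of Vanneuville's proof of subcritical sharpness.
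\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

We study the \textit{random-cluster model in a random medium}. Fix $q\ge1$. Given a finite graph $G=(V,E)$, possibly with loops and multiple edges, and couplings $K\in[0,\infty]^E$, let
\[
\phi_K(\omega)\propto q^{k(\omega)}\prod_{e\in E}\big(1-\ee^{-K_e}\big)^{\omega_e}\big(\ee^{-K_e}\big)^{1-\omega_e},\qquad \omega\in\{0,1\}^E,
\]
where $k(\omega)$ is the number of clusters. We identify $\omega$ with its set of open edges. Let $(J_e)$ be i.i.d.\ variables in $[0,\infty)$ with $\Pro[J_e>0]>0$. The \textit{averaged measure} at inverse temperature $\beta$ is
\[
\Phi_{G,\beta}=\E\big[\phi_{\beta J}\big].
\]
For integer $q\ge2$, it represents the Potts ferromagnet with quenched couplings $J$. The case $q=2$, $J_e\in\{0,1\}$ is the bond-diluted Ising model.

\smallskip

Fix $d\ge2$. Distances and diameters in $\Z^d$ refer to the sup norm. We write $\Lambda_n(x)$ for the box of radius $n$ around $x$, $\partial\Lambda_n(x)$ for the set of vertices at distance $n$ from $x$, and $\Lambda_n=\Lambda_n(0)$. Let $\Phi^w_{\Lambda_n,\beta}$ be the averaged measure on $\Lambda_n$ with all the vertices of $\partial\Lambda_n$ identified. By monotonicity, $\Phi_{\Lambda_n,\beta}$ and $\Phi^w_{\Lambda_n,\beta}$ converge to measures $\Phi^f_\beta$ and $\Phi^w_\beta$ that are invariant under the symmetries of $\Z^d$. The \textit{critical point} is
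\[
\beta_c=\inf\big\{\beta>0:\Phi^w_\beta[0\lr\infty]>0\big\}.
\]
The \textit{slab} $S_{N,H}$ is the graph formed by the edges with at least one endpoint in $\{1,\dots,N-1\}^{d-1}\times\{1,\dots,H-1\}$. Our main result says that supercritical connections survive in a slab with free boundary conditions.

\begin{theorem}\label{thm:slab}
Let $\beta>\beta_c$. If $d\ge3$, there exists $H$ such that
\[
\inf_{N\ge2}\ \inf_{x,y\in S_{N,H}}\Phi_{S_{N,H},\beta}[x\lr y]>0.
\]
If $d=2$ and $H=\lfloor\sqrt N\rfloor$, the $\Phi_{S_{N,H},\beta}$-probability that an open path joins the left and right sides of $S_{N,H}$ tends to $1$ as $N\to\infty$.
\end{theorem}

Wouts \cite[Section 2.2]{Wou08} introduced this slab percolation condition, called (SP), and conjectured that its threshold is the percolation threshold. As he explains, this holds for $q=1$, because the averaged measure is then Bernoulli percolation. For $q>1$, the comparison inequalities of Aizenman, Chayes, Chayes and Newman \cite{ACCN87} give (SP) when $\beta$ is large.

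For constant couplings, which are a degenerate case of our setting, the condition goes back to Pisztora \cite{Pis96}. The classical results are due to Grimmett and Marstrand \cite{GM90} for $q=1$ and to Bodineau \cite{Bod05} for $q=2$. See \cite{CMT24,DERST26} for recent proofs and extensions of the former, and \cite{Sev24,GKPPS26} for the latter. Disorder obstructs both lines of argument. The proofs for $q=1$ use that the configuration outside an explored cluster is fresh, whereas under $\Phi_{G,\beta}$ a cluster biases the couplings around it. The proofs for $q=2$ rest on the surface tension bound of Lebowitz and Pfister \cite{LP81}, which uses that the magnetization is bounded below uniformly in space.

\smallskip

We start from another idea. Building on Russo \cite{Rus82}, Vanneuville \cite{Van23} proved \textit{subcritical} sharpness for Bernoulli percolation by showing, along an exploration, that a suitable conditioning has less effect than a small change of parameter. Such comparisons can be made for the couplings as well as for the edges. Given a non-empty event $A$, let $h_A(\omega)$ be the least number of edges whose state must be changed to bring $\omega$ into $A$.

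\begin{theorem}\label{thm:comp}
Let $0<\beta<\beta'$. There exists $c>0$ such that, for every finite graph $G$ and every non-empty event $A$,
\begin{align*}
\Phi_{G,\beta'}[A]&\le\exp\big(-c\,\Phi_{G,\beta}[h_A]\big)&&\text{if $A$ is decreasing,}\\
\Phi_{G,\beta}[A]&\le\exp\big(-c\,\Phi_{G,\beta'}[h_A]\big)&&\text{if $A$ is increasing.}
\end{align*}
\end{theorem}

For deterministic couplings, this is essentially an inequality of Grimmett and Piza \cite{GP97}. Most of our work consists in showing that Theorem \ref{thm:comp} can replace the Markov property in a proof of Theorem \ref{thm:slab}. As a consequence, the coarse graining of \cite{Wou08} holds in the whole supercritical phase.

\begin{theorem}\label{thm:cg}
Assume that $J_e\le1$ and let $\beta>\beta_c$. Let $\phi^{\xi}_{N}$ be the random-cluster measure with couplings $\beta J$ and boundary condition $\xi$ on the edges that meet $\{1,\dots,N-1\}^d$. There exist $c,C>0$ such that, for $N$ large and $C\log N\le l\le N$,
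\[
\E\inf_\xi\phi^\xi_N\left[\begin{array}{c}\text{some cluster touches every face of the box,}\\ \text{and no other cluster has diameter $\ge l$}\end{array}\right]\ge1-\ee^{-cl}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:cg} from Theorem \ref{thm:slab}]
This is the conclusion of \cite[Theorem 2.1]{Wou08}, whose only hypothesis is (SP).
\end{proof}

\noindent\textbf{Plan of the remaining sections:}
\begin{itemize}
\item Section \ref{sec:ideas} describes the argument informally.
\item Section \ref{sec:comp} proves Theorem \ref{thm:comp}, and Sections \ref{sec:paths} and \ref{sec:proof} prove Theorem \ref{thm:slab}.
\item Section \ref{sec:persp} discusses the scope of the method and some questions.
\end{itemize}

\section{The ideas of the proof}\label{sec:ideas}

Conditioning on $A$ may have a large effect on a single edge, so we soften it and tilt by $\ee^{-\lambda h_A}$. As with the ghost field of \cite{Van23}, each edge then has a small effect on the tilt, and this effect is beaten by a small change of $\beta$. The couplings are tilted too. After a second softening we reveal them one at a time, and find that their bias is also beaten by a small change of $\beta$. This gives Theorem \ref{thm:comp}.

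\smallskip

What does this say about the supercritical phase? If two sets are joined by $F$ edge-disjoint open paths, one must close $kF$ edges to force $k$ closed edges on every path between them. So the number of closed edges that one has to cross has an exponential tail with a \textit{large} rate. From this we will deduce the following picture.
\begin{center}
\textit{Every} vertex of a box of size $L$ is joined to distance $L$ by a path with\\ $o(\log L)$ closed edges near its start and boundedly many elsewhere.
\end{center}

We then show that any such configuration is glued together by an independent sprinkling. A given set of $o(\log L)$ edges is opened with probability $L^{-o(1)}$. So a cluster of polynomial size merges with many of its neighbours, and one of these gets past its next closed edge. This removes the far closed edges one layer at a time.

Finally, the picture above survives the closing of a bounded number of edges. Theorem \ref{thm:comp} turns this robustness into a Peierls estimate in the slab.

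\section{A general comparison between tilting and changing $\beta$}\label{sec:comp}

We write $\preceq$ for stochastic domination, and call \textit{$\eps$-sprinkling} a Bernoulli percolation of parameter $\eps$ that is independent of everything else. We use the following standard facts \cite[Chapters 3 and 4]{Gri06}. The measure $\phi_K$ satisfies the FKG inequality and is stochastically increasing in $K$. Its restriction to a box lies between the free and wired measures of that box. Conditioning on $\omega_e=1$ or $\omega_e=0$ amounts to replacing $K_e$ by $\infty$ or $0$. By the Harris inequality for $J$, the averaged measures also satisfy FKG.

\paragraph{A. Sprinkling.} Fix a finite graph $G$ and omit it from the notation. Let $K^{e,t}$ be $K$ with $K_e$ replaced by $t$. Then
\begin{equation}\label{eq:edge}
\phi_K=\pi_a(K_e)\,\phi_{K^{e,\infty}}+\big(1-\pi_a(K_e)\big)\,\phi_{K^{e,0}},\qquad \pi_a(t)=\frac{a(\ee^t-1)}{1+a(\ee^t-1)},
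\end{equation}
where $a\in[1/q,1]$ does not depend on $K_e$. Since $\ee^{-t}/q\le\pi_a'(t)\le q\ee^{-t}$, for fixed $a$ we have
\begin{equation}\label{eq:kappa}
\frac{d}{d\beta}\E\big[\pi_a(\beta J_e)\big]\ge\kappa(\beta):=\frac1q\E\big[J_e\ee^{-\beta J_e}\big]>0.
\end{equation}
For a law $\nu$ on $[0,\infty]$, let $\Phi_\nu=\int\phi_K\,d\nu^{\otimes E}(K)$. Given $\eps$, set
\[
\nu^-=(1-\eps)\nu+\eps\delta_0,\qquad \nu^+=(1-\eps)\nu+\eps\delta_\infty .
\]
Let $\nu_\beta$ be the law of $\beta J_e$. The next lemma is an edge-by-edge comparison as in \cite{ACCN87}.

\begin{lemma}\label{lem:spr}
Let $0<\beta<\beta'$. For all small enough $\eps>0$, uniformly in $G$,
\[
\Phi_{\nu_\beta^+}\preceq\Phi_{\beta'}\quad\text{and}\quad\Phi_\beta\preceq\Phi_{\nu_{\beta'}^-}.
\]
In particular, if $\omega\sim\Phi_\beta$, $\omega'\sim\Phi_{\beta'}$ and $\gamma$ is an $\eps$-sprinkling, then $\omega\cup\gamma\preceq\omega'$ and $\omega\preceq\omega'\setminus\gamma$.
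\end{lemma}

\begin{proof}
Take $\eps\le(\beta'-\beta)\kappa(\beta')$ and change the laws of the couplings one at a time. Given the other couplings, \eqref{eq:edge} shows that the probability of an increasing event is a non-decreasing function of the mean of $\pi_a(K_e)$. By \eqref{eq:kappa}, this mean gains at least $\eps$ from $\nu_\beta$ to $\nu_{\beta'}$, while it changes by at most $\eps$ from $\nu$ to $\nu^\pm$. This proves the first claim. For the second, note that $\omega\cup\gamma\preceq\Phi_{\nu_\beta^+}$ and $\Phi_{\nu_{\beta'}^-}\preceq\omega'\setminus\gamma$ by monotonicity in $K$.
\end{proof}

\paragraph{B. Exploring the couplings.} The following is our version of the exploration criterion of \cite[Section 3]{Van23}.

\begin{lemma}\label{lem:expl}
Let $W:[0,\infty]^E\to(0,\infty)$ be continuous, and assume that changing one coordinate multiplies $W$ by at least $1-\eps$. Then the probability measure $\mu\propto W\,\nu^{\otimes E}$ satisfies
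\[
(\nu^-)^{\otimes E}\preceq\mu\preceq(\nu^+)^{\otimes E}.
\]
\end{lemma}

\begin{proof}
Reveal the coordinates one by one under $\mu$. Given the past, the density of the next coordinate with respect to $\nu$ is proportional to the average of $W$ over the later coordinates. Its minimum is thus at least $1-\eps$ times its maximum, hence at least $1-\eps$. So the conditional law has the form $(1-\eps)\nu+\eps\nu'$ and lies stochastically between $\nu^-$ and $\nu^+$. We conclude by using the quantile coupling at each step.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
Let $\beta_1=\sqrt{\beta\beta'}$ and $\ee^\lambda=\beta'/\beta_1=\beta_1/\beta$. Choose $\eps$ so that Lemma \ref{lem:spr} holds for both $(\beta,\beta_1)$ and $(\beta_1,\beta')$. Assume first that $A$ is decreasing. Then $h=h_A$ is increasing, and changes by at most $1$ when one edge is flipped. Define
\[
g(K)=-\log\phi_K\big[\ee^{-\lambda h}\big]\ge0.
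\]
This function is increasing in $K$, and $\phi_K[A]\le\ee^{-g(K)}$.

\textit{The edges.} For $u\in[0,\lambda]$, let $\phi_K^u\propto\ee^{-uh}\phi_K$. By convexity, $\ee^{t}-1\ge\ee^\lambda\big(\exp(\ee^{-\lambda}t)-1\big)$ for $t\ge0$. So the density of $\phi_K^u$ with respect to $\phi_{\ee^{-\lambda}K}$ is increasing (edges with $K_e\in\{0,\infty\}$ are frozen under both measures). By FKG, $\phi_{\ee^{-\lambda}K}\preceq\phi^u_K$, and therefore
\begin{equation}\label{eq:g}
g(K)=\int_0^\lambda\phi_K^u[h]\,du\ge\lambda\,\phi_{\ee^{-\lambda}K}[h].
\end{equation}

\textit{The couplings.} The weight of $\omega_{|E\setminus\{e\}}$ depends on $K_e$ only through a factor in $[1/q,1]$. So changing $K_e$ changes $g$ by at most $b=\lambda+2\log q$. Let $s=\min(1,\eps/b)$. For $u\in[0,s]$, Lemma \ref{lem:expl} applies to $\mu_u\propto\ee^{-ug}\nu_{\beta'}^{\otimes E}$. Combining it with \eqref{eq:g} and Lemma \ref{lem:spr}, we get
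\[
-\log\E\big[\ee^{-sg(\beta'J)}\big]=\int_0^s\mu_u[g]\,du\ge s\int g\,d(\nu_{\beta'}^-)^{\otimes E}\ge s\lambda\,\Phi_{\nu_{\beta_1}^-}[h]\ge s\lambda\,\Phi_\beta[h].
\]
Since $\phi_K[A]\le\ee^{-g(K)}\le\ee^{-sg(K)}$, the first inequality follows with $c=s\lambda$.

If $A$ is increasing, then $h$ and $g$ are decreasing. Now $\phi_K^u\preceq\phi_{\ee^\lambda K}$, so $g(K)\ge\lambda\phi_{\ee^\lambda K}[h]$. We tilt $\nu_\beta^{\otimes E}$ instead, and the upper bound in Lemma \ref{lem:expl} gives $\mu_u[g]\ge\lambda\Phi_{\nu_{\beta_1}^+}[h]\ge\lambda\Phi_{\beta'}[h]$. We conclude in the same way.
\end{proof}

The constants do not depend on $G$, so Lemma \ref{lem:spr} and Theorem \ref{thm:comp} also hold for $\Phi^w_\beta$ and local events.

\paragraph{C. Two consequences.} For a box $\Lambda$ and $X,Y\subseteq\Lambda$, let $T_\Lambda(X,Y)$ be the least number of closed edges on a path from $X$ to $Y$ in $\Lambda$. The next lemma stands in for the BK inequality.

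\begin{lemma}\label{lem:bk}
Let $0<\beta<\beta'$. There exists $c>0$ such that, for all $\Lambda,X,Y$ and $k\ge1$,
\[
\Phi^w_{\beta'}\big[T_\Lambda(X,Y)\ge k\big]\le\Phi^w_\beta\big[X\nlr Y\text{ in }\Lambda\big]^{ck}.
\]
\end{lemma}

\begin{proof}
We may assume that $A=\{T_\Lambda(X,Y)\ge k\}$ is non-empty. Let $F$ be the maximal number of edge-disjoint open paths from $X$ to $Y$ in $\Lambda$, and fix $\beta_1\in(\beta,\beta')$. By Menger's theorem, closing some set of $F$ edges disconnects $X$ from $Y$. So Lemma \ref{lem:spr} and Jensen's inequality give
\[
\Phi^w_\beta[X\nlr Y\text{ in }\Lambda]\ge\Phi^w_{\beta_1}\big[\eps^F\big]\ge\eps^{\Phi^w_{\beta_1}[F]}.
\]
Since $h_A\ge kF$, the result follows from Theorem \ref{thm:comp} applied to $(\beta_1,\beta')$.
\end{proof}

\begin{lemma}\label{lem:fw}
If $0<\beta<\beta'$, then $\Phi^w_\beta[A]\le\Phi^f_{\beta'}[A]$ for every local increasing event $A$.
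\end{lemma}

\begin{proof}
(For bounded couplings, see also \cite{Wou08}.) Say that $A$ depends on $n$ edges of $\Lambda_r$, and let $f=\frac1n\sum_{x\in\Lambda_{N-r}}1_{A+x}$. Let $u=\Phi^w_{\Lambda_N,\beta}[f]-N^{d-1/2}$ and $B=\{f\le u\}$. Flipping an edge changes $f$ by at most $1$, so $h_B\ge f-u$ if $B$ is non-empty. The density of the free measure with respect to the wired one is at most $q^{|\partial\Lambda_N|}$. Thus Theorem \ref{thm:comp} gives
\[
\Phi_{\Lambda_N,\beta'}[B]\le q^{|\partial\Lambda_N|}\exp\big(-cN^{d-1/2}\big)\longrightarrow0,
\]
and so $\Phi_{\Lambda_N,\beta'}[f]\ge\Phi^w_{\Lambda_N,\beta}[f]-o(N^d)$. It remains to use $\Phi_{\Lambda_N,\beta'}[A+x]\le\Phi^f_{\beta'}[A]$ and $\Phi^w_{\Lambda_N,\beta}[A+x]\ge\Phi^w_\beta[A]$.
\end{proof}

\section{Paths with few closed edges}\label{sec:paths}

From now on, $c$ and $C$ are positive constants that may change from line to line. They may depend on $d$, $q$, the law of $J_e$ and the temperatures involved.

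\begin{definition}
Let $R_0=\lfloor L^{1/4}\rfloor$. We let $\calE(L,m,\eta)$ be the event that, for every $x\in\Lambda_{2L}$, there is $y\in\Lambda_{R_0}(x)$ with
\[
T_{\Lambda_{R_0}(x)}(x,y)\le\eta\log L\qquad\text{and}\qquad T_{\Lambda_L(x)}\big(y,\partial\Lambda_L(x)\big)\le m.
\]
This event is increasing and depends only on the edges of $\Lambda_{3L}$.
\end{definition}

\begin{proposition}\label{prop:paths}
Let $\beta>\beta_c$. There exists an integer $m$ such that, for every $\eta>0$,
\[
\lim_{L\to\infty}\Phi^w_\beta\big[\calE(L,m,\eta)\big]=1.
\]
\end{proposition}

It is essential that $m$ does not depend on $\eta$. We will apply Lemma \ref{lem:bk} to two a priori estimates.

\paragraph{A. Connecting a box to infinity.}

\begin{lemma}\label{lem:far}
Let $\beta>\beta_c$. There exists $c>0$ such that $\Phi^w_\beta[\Lambda_s\nlr\infty]\le s^{-c}$ for $s$ large.
\end{lemma}

We use the influence theorem of \cite{BKKKL92}, in the form given in \cite[Section 4.5]{Gri10}. There is a universal $c>0$ such that every increasing Borel set $B\subseteq[0,1]^n$ of measure $\mu\in(0,1)$ satisfies
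\begin{equation}\label{eq:bkkkl}
\sum_i\mathrm{Inf}_i\ge c\,\mu(1-\mu)\log\frac1{2\max_i\mathrm{Inf}_i}.
\end{equation}
Here $\mathrm{Inf}_i$ is the probability that $1_B$ is not a.e.\ constant on the line in direction $i$ through a uniform point. The encoding below is adapted from \cite{GG06}. See \cite{DKT21} for a related use of sharp thresholds.

\begin{proof}
Fix $\beta_0\in(\beta_c,\beta)$. By Lemma \ref{lem:fw}, $\theta=\Phi^f_{\beta_0}[0\lr\infty]>0$. Let $N>2s$, and write $\Phi_b$ for the averaged measure on a torus of side $n\gg N$, where $b\in[\beta_0,\beta]$. For an increasing event $A$, let
\[
I_e(A)=\E\big[\phi_{K^{e,\infty}}[A]-\phi_{K^{e,0}}[A]\big],\qquad K=bJ.
\]
By \eqref{eq:edge} and \eqref{eq:kappa},
\begin{equation}\label{eq:inf1}
\frac d{db}\Phi_b[A]\ge\kappa(\beta)\sum_eI_e(A),\qquad |I_e(A)-I_e(A')|\le C\,\Phi_b[A\triangle A'].
\end{equation}
The second bound holds because the mean of $\pi_a(bJ_e)$ is bounded away from $0$ and $1$.

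Write each $J_e$ as a non-decreasing function of a uniform variable $U'_e$. Then sample the edges in a fixed order, opening $e$ when a further uniform variable $U_e$ exceeds the conditional probability that $e$ is closed. This probability is computed with the couplings of the earlier edges set to $\infty$ or $0$ according to their states. The resulting configuration is increasing in $K$ and $U$. Whatever the values of $U_e$ and $U_e'$, it lies between the two configurations obtained with $K_e=0$ and $K_e=\infty$. So both variables have influence at most $I_e(A)$, and \eqref{eq:bkkkl} gives
\begin{equation}\label{eq:inf2}
\sum_eI_e(A)\ge c\,\Phi_b[A]\big(1-\Phi_b[A]\big)\log\frac1{2\max_eI_e(A)}.
\end{equation}

Let $A_r=\{\Lambda_r\lr\partial\Lambda_{N-r}\}$ and $u=\lfloor\sqrt s\rfloor$. The events $A_{r+u}\setminus A_{r-u}$, for odd multiples $r\le s-u$ of $u$, are disjoint. By averaging over $r$ and Markov's inequality, there is such an $r$ with $\Phi_b[A_{r+u}\setminus A_{r-u}]\le C/u$ for a set of $b$ of measure at least $(\beta-\beta_0)/2$. Fix such a $b$. For $x\in\Lambda_u$ we have $A_{r-u}\subseteq A_r+x\subseteq A_{r+u}$. So \eqref{eq:inf1} and translation invariance give $I_e(A_r)\le I_{e-x}(A_r)+C/u$. Averaging over $x$,
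\[
\max_eI_e(A_r)\le u^{-2}\sum_eI_e(A_r)+C/u.
\]
Hence either the sum is at least $u$ or the maximum is at most $C/u$. In both cases, \eqref{eq:inf1} and \eqref{eq:inf2} yield
\[
\frac d{db}\log\frac{\Phi_b[A_r]}{1-\Phi_b[A_r]}\ge c\log s.
\]
For the other values of $b$, this derivative is non-negative. For $n$ large, $\Phi_{\beta_0}[A_r]\ge\theta/2$ by comparison with free boxes. Therefore $1-\Phi_\beta[A_s]\le1-\Phi_\beta[A_r]\le(2/\theta)s^{-c}$. We let $n\to\infty$, comparing with wired boxes, and then let $N\to\infty$.
\end{proof}

\paragraph{B. Connecting two boxes locally.} The next lemma adapts arguments of Aizenman, Kesten and Newman \cite{AKN87} and Cerf \cite{Cer15}.

\begin{lemma}\label{lem:near}
Let $\beta>\beta_c$. There exists an integer $C_0$ such that the following holds. For every $\rho>0$ there exists $r$ such that, for $s$ large and all $y\in\Lambda_s$,
\[
\Phi^w_\beta\big[\Lambda_r\nlr\Lambda_r(y)\text{ in }\Lambda_{s^{C_0}}\big]\le\rho.
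\]
\end{lemma}

\begin{proof}
Fix $\beta_c<\beta_0<\beta_1<\beta_2<\beta$.

\textit{Step 1: logarithmic passage times.} By a union bound and symmetry, for every $n$ there is $z\in\partial\Lambda_n$ with $z_1=n$ and $\Phi^w_{\beta_0}[0\lr z\text{ in }\Lambda_n]\ge cn^{1-d}$. By reflection and FKG, $0$ is connected to $(2n,0,\dots,0)$ in $\Lambda_{3n}$ with probability at least $cn^{2-2d}$. Using this in each direction, with single edges to fix the parities, we get
\[
\Phi^w_{\beta_0}[v\lr v'\text{ in }\Lambda_{8s}]\ge s^{-C}\qquad\text{for all }v,v'\in\Lambda_{2s},\ s\ge2.
\]
For this event, $h_A$ equals $T=T_{\Lambda_{8s}}(v,v')$. So Theorem \ref{thm:comp} gives $\Phi^w_{\beta_1}[T]\le C\log s$. Since $h_{\{T\ge k\}}\ge k-T$, it also gives $\Phi^w_{\beta_2}[T\ge k]\le\ee^{-c(k-C\log s)}$. Thus, for some $C_1$, the event
\[
B=\big\{T_{\Lambda_{8s}}(v,v')\le C_1\log s\text{ for all }v,v'\in\Lambda_{2s}\big\}
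\]
has $\Phi^w_{\beta_2}$-probability tending to $1$.

\textit{Step 2: two arms.} Let $\omega\sim\Phi^w_{\beta_2}$, let $\eps$ be given by Lemma \ref{lem:spr} for $(\beta_2,\beta)$, and let $\omega_t$ be the union of $\omega$ with a $t$-sprinkling. Let $\Two_e(\Lambda)$ be the event that the endpoints of $e$ lie in distinct clusters of the configuration restricted to $\Lambda$, both meeting $\partial\Lambda$. It implies $\Two_e(\Lambda')$ for every box $\Lambda'\subseteq\Lambda$ that contains $e$.

Opening $e$ decreases the number of clusters of $\Lambda_{2n}$ that meet $\partial\Lambda_{2n}$ by one if $\Two_e(\Lambda_{2n})$ holds, and leaves it unchanged otherwise. So Russo's formula for the sprinkling gives
\[
\int_{\eps/2}^{\eps}\sum_{e}\Pro\big[\omega_t\in\Two_e(\Lambda_{2n})\big]\,dt\le|\partial\Lambda_{2n}|.
\]
Fix $t\in[\eps/2,\eps]$ for which the sum is at most $Cn^{d-1}$. Suppose that $n\ge8s$ and that $e$ is an edge of $\Lambda_{8s}$. For every $z\in\Lambda_n$, translation invariance gives $\Pro[\omega_t\in\Two_e(\Lambda_{3n})]\le\Pro[\omega_t\in\Two_{e+z}(\Lambda_{2n})]$. Averaging over $z$,
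\begin{equation}\label{eq:two}
\Pro\big[\omega_t\in\Two_e(\Lambda_{3n})\big]\le C/n.
\end{equation}

\textit{Step 3: conclusion.} By Lemma \ref{lem:far}, choose $r$ with $\Phi^w_{\beta_2}[\Lambda_r\nlr\infty]\le\rho/4$. Suppose that $\omega\in B$ and that some $v\in\Lambda_r$ and $v'\in\Lambda_r(y)$ lie in infinite $\omega$-clusters. As functions of $\omega$, choose such $v,v'$ and distinct edges $e_1,\dots,e_j$ of $\Lambda_{8s}$, with $j\le C_1\log s$, whose opening connects $v$ to $v'$ in $\Lambda_{8s}$.

If $v$ and $v'$ are not $\omega_t$-connected in $\Lambda_{3n}$, open these edges in order. For some $i$ we then have $\omega_t\cup\{e_1,\dots,e_{i-1}\}\in\Two_{e_i}(\Lambda_{3n})$. Given $\omega$, the law of this configuration is at most $t^{-j}$ times the law of $\omega_t$. So \eqref{eq:two} gives
\[
\Pro\big[\Lambda_r\nlr\Lambda_r(y)\text{ in }\omega_t\cap\Lambda_{3n}\big]\le\frac\rho2+\Phi^w_{\beta_2}[B^c]+\Big(\frac2\eps\Big)^{C_1\log s}\frac{Cs^d}n.
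\]
Take $n=\lfloor s^{C_0}/3\rfloor$, with $C_0$ so large that the last term tends to $0$. This choice does not involve $\rho$. We conclude since $\omega_t\preceq\Phi^w_\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:paths}]
Apply Lemmas \ref{lem:far} and \ref{lem:near} at some $\beta_0\in(\beta_c,\beta)$, and let $s=\lfloor R_0^{1/C_0}\rfloor$. By Lemma \ref{lem:bk},
\[
\Phi^w_\beta\big[T_{\Lambda_L(x)}\big(\Lambda_s(x),\partial\Lambda_L(x)\big)\ge m\big]\le s^{-cm}.
\]
Fix $m$ so that this is $O(L^{-2d})$. Next let $y\in\Lambda_s(x)$. Every vertex of a box of radius $r$ is within $dr$ steps of its centre, so Lemma \ref{lem:bk} also gives
\[
\Phi^w_\beta\big[T_{\Lambda_{R_0}(x)}(x,y)>\eta\log L\big]\le\rho^{\,c(\eta\log L-2dr)},
\]
where $c$ does not depend on $\rho$. For $\rho$ small enough in terms of $\eta$, this is $O(L^{-3d})$. A union bound over $x\in\Lambda_{2L}$ and $y\in\Lambda_s(x)$ ends the proof.
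\end{proof}

\section{Proof of Theorem \ref{thm:slab}}\label{sec:proof}

Let $L$ be even and let $\ell=L^{3/4}$.

\begin{definition}
A triple of configurations $(\omega,\gamma,\gamma')$ is \textit{good} if:
\begin{itemize}
\item $\omega\cup\gamma$ has an open path of diameter at least $\ell$ in $\Lambda_{L/2}$;
\item any two $(\omega\cup\gamma)$-open paths of diameter at least $\ell$ in $\Lambda_L$ are connected by $\omega\cup\gamma\cup\gamma'$ inside $\Lambda_{3L}$.
\end{itemize}
\end{definition}

In the next statement, $\omega$ is deterministic.

\begin{proposition}\label{prop:glue}
Let $m\ge0$ be an integer, let $\eps\in(0,1)$, and let $\gamma,\gamma'$ be two $\eps$-sprinklings. There exists $\eta>0$ such that
\[
\lim_{L\to\infty}\ \inf_{\omega\in\calE(L,m,\eta)}\Pro\big[(\omega,\gamma,\gamma')\text{ is good}\big]=1.
\]
\end{proposition}

\paragraph{A. One round of sprinkling.} We need many independent rounds, but we cannot afford to lower their density. So we separate them in space. Let $R,\tau\ge1$ be integers and let $\zeta^1,\dots,\zeta^d$ be $\delta$-sprinklings. For $1\le t\le\tau$, let $\gamma_t$ be the set of edges that, for some $i$, belong to $\zeta^i$ and lie in a layer $\{x:|x_i-u|\le R\}$ with $u\in3R(t+\tau\Z)$. Parallel layers are disjoint, so the \textit{rounds} $\gamma_1,\dots,\gamma_\tau$ are independent.

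\begin{lemma}\label{lem:round}
For each $x\in\Lambda_n$, let $S_x$ be a set of at most $k$ edges of $\Lambda_R(x)$. Let $U\subseteq\Lambda_n$, and assume that both $U$ and $\Lambda_n\setminus U$ contain a lattice path of diameter at least $D$. Then, for each $t$, with probability at least
\[
1-\exp\big(-\lfloor D/(3R\tau)\rfloor\,\delta^{2k+1}\big),
\]
there is an edge $xy$ with $x\in U$, $y\in\Lambda_n\setminus U$ and $S_x\cup S_y\cup\{xy\}\subseteq\gamma_t$.
\end{lemma}

\begin{proof}
Call a slice $\{x\in\Lambda_n:x_i=u\}$ \textit{mixed} if it meets both $U$ and its complement. We claim that there are $D$ consecutive parallel mixed slices. Each of the two paths meets $D$ consecutive parallel slices. If neither family is entirely mixed, then one slice lies in $U$ and another lies in its complement. These two slices are disjoint, hence parallel. Then every slice in another direction is mixed, which proves the claim.

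Say that the $D$ slices are orthogonal to direction $i$. Slices are connected, so each contains an edge $xy$ from $U$ to its complement. At least $\lfloor D/(3R\tau)\rfloor$ of them have $u\in3R(t+\tau\Z)$. The corresponding sets $S_x\cup S_y\cup\{xy\}$ lie in disjoint layers, and each is contained in $\zeta^i$ with probability at least $\delta^{2k+1}$.
\end{proof}

\paragraph{B. Removing the closed edges.} Step 2 below is the halving argument of Benjamini and Tassion \cite{BT17}, also used in \cite{CMT24,Sev24}. Step 1 reduces our hypothesis to one where that argument applies.

\begin{proof}[Proof of Proposition \ref{prop:glue}]
All clusters and paths are taken in $\Lambda_{3L}$. A cluster is \textit{long} if its diameter is at least $\ell$. The \textit{depth} of a vertex, or of its cluster, is the least number of closed edges on a path from it to a long cluster. Each cluster of depth $i\ge1$ has a closed edge leading to a cluster of depth $i-1$. We choose one and call it the \textit{exit} of the cluster. Distinct clusters of the same depth have distinct exits. Set
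\[
\delta=\frac{\eps}{(m+1)(d+1)},\qquad\alpha=\frac1{4(m+1)},\qquad\eta=\frac{\alpha}{4\log(1/\delta)},\qquad\tau=\lceil\log^2L\rceil.
\]
Starting from $R_0=\lfloor L^{1/4}\rfloor$ and $n_0=2L$, let
\[
D_j=\lceil L^\alpha\rceil R_j,\qquad R_{j+1}=2D_j,\qquad n_{j+1}=n_j-2D_j.
\]
Then $D_m=O(\sqrt L)$. With $R=R_j$, $D=D_j$ and $k\le\eta\log L+m$, the failure probability in Lemma \ref{lem:round} is at most $\exp(-L^{\alpha/3})$ for $L$ large. We will use that lemma $O(\tau L^d)$ times, each time conditionally on the previous rounds. So with probability tending to $1$, it succeeds every time.

For $0\le j\le m$, consider the following increasing property of a configuration.
\begin{center}
$(P_j)$: every $x\in\Lambda_{n_j}$ is joined to a vertex $a(x)$ of depth at most $m-j$\\ by a path in $\Lambda_{R_j}(x)$ with at most $\eta\log L+j$ closed edges.
\end{center}
We let $S_x$ be the set of these closed edges, and we always take $a(x)=x$ and $S_x=\emptyset$ when $x$ itself has depth at most $m-j$. If $xy$ is an edge, opening $S_x\cup S_y\cup\{xy\}$ connects $a(x)$ to $a(y)$.

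Every $\omega\in\calE(L,m,\eta)$ satisfies $(P_0)$ for $L$ large. Indeed, a path of diameter at least $L-R_0$ with at most $m$ closed edges contains an open piece of diameter at least $\ell$.

\medskip

\textit{Step 1: from $(P_j)$ to $(P_{j+1})$.} Let $j<m$ and let $\xi$ satisfy $(P_j)$. Build rounds with $R=R_j$, let $\xi_t=\xi\cup\gamma_1\cup\dots\cup\gamma_t$, and let $\zeta$ be one more $\delta$-sprinkling. We show that $\xi_\tau\cup\zeta$ satisfies $(P_{j+1})$ with probability tending to $1$.

Let $x\in\Lambda_{n_{j+1}}$ and let $X$ be the $\xi$-cluster of $a(x)$. We may assume that $X$ has depth exactly $m-j$. If $X\subseteq\Lambda_{D_j-1}(a(x))$, we extend the path of $x$ through $X$ and across its exit. This adds one closed edge and stays in $\Lambda_{R_{j+1}}(x)$, as required.

Otherwise, $X$ contains a path of diameter $D_j$ inside $\Lambda_{n_j}$. We show that the depth of $X$ drops. Let $X_t$ be the $\xi_t$-cluster that contains $X$. Suppose that $X_{t-1}$ is not long, and let
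\[
U=\{z\in\Lambda_{n_j}:a(z)\in X_{t-1}\}.
\]
This set contains $X\cap\Lambda_{n_j}$. Its diameter is at most $\ell+2R_j$, so it misses a whole face of $\Lambda_{n_j}$. By Lemma \ref{lem:round}, $X_t$ contains a $\xi$-cluster of depth at most $m-j$ that was not in $X_{t-1}$.

After $\tau$ rounds, there are three possibilities, where depths and exits refer to $\xi$. Either $X_\tau$ is long, or it contains a cluster of depth less than $m-j$, or it contains $\tau$ clusters of depth $m-j$. In the first two cases we are done. In the third, $\zeta$ opens one of the $\tau$ exits, except with probability $(1-\delta)^\tau=o(L^{-d})$. A union bound over $x$ completes the step.

The $m$ applications of this step use $m(d+1)$ sprinklings of density $\delta$, whose union is dominated by $\gamma$. So $\omega\cup\gamma$ satisfies $(P_m)$ with probability tending to $1$.

\medskip

\textit{Step 2: uniqueness.} Condition on $\xi=\omega\cup\gamma$ satisfying $(P_m)$. The cluster of $a(0)$ is long, which gives the first item in the definition of a good triple. Build rounds with $R=R_m$, coupled so as to be contained in $\gamma'$, and define $\xi_t$ as before. Let $V_t=\Lambda_{n_m-2tD_m}$, and let $N_t$ be the number of $\xi_t$-clusters that meet $a(V_t)$. We claim that
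\begin{equation}\label{eq:half}
N_t\le\max(1,N_{t-1}/2).
\end{equation}
This is clear if only one $\xi_{t-1}$-cluster meets $a(V_t)$. Otherwise, let $X$ be any of these clusters and let $U=\{z\in V_{t-1}:a(z)\in X\}$. For $x\in V_t$, the $\xi$-cluster of $a(x)$ has diameter at least $\ell\ge2D_m$. So it contains a path of diameter $D_m$ inside $V_{t-1}$, and $a(z)=z$ along this path. Hence both $U$ and $V_{t-1}\setminus U$ contain such a path. By Lemma \ref{lem:round}, round $t$ joins $X$ to another $\xi_{t-1}$-cluster that meets $a(V_{t-1})$. Thus each cluster counted by $N_t$ contains at least two clusters counted by $N_{t-1}$, which proves \eqref{eq:half}.

For $L$ large we have $N_0\le2^\tau$ and $\Lambda_L\subseteq V_\tau$. So $N_\tau=1$, and all the long $\xi$-clusters that meet $\Lambda_L$ are connected in $\xi\cup\gamma'$.
\end{proof}

\paragraph{C. A Peierls argument in the slab.}

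\begin{proof}[Proof of Theorem \ref{thm:slab}]
Fix $\beta_c<\beta_1<\beta_2<\beta_3<\beta$, and let $\rho>0$ be a small constant depending only on $d$. We choose the other parameters in the following order.
\begin{itemize}
\item $m$ is given by Proposition \ref{prop:paths} at $\beta_1$.
\item $j$ is an integer with $\ee^{-cj/2}\le\rho$, where $c$ is given by Theorem \ref{thm:comp} for $(\beta_2,\beta_3)$.
\item $\eps$ is such that Lemma \ref{lem:spr} holds for $(\beta_3,\beta)$ with $3\eps$.
\item $\eta$ is given by Proposition \ref{prop:glue} for $m+j$ and $\eps$.
\item $L$ is even and so large that $j\le\frac\eta2\log L$, that the infimum in Proposition \ref{prop:glue} is at least $1-\rho$, and that $\calE=\calE(L,m,\eta/2)$ satisfies $\Phi^w_{\beta_1}[\calE]\ge3/4$.
\item $M\ge3L$ is such that $\Phi_{\Lambda_M,\beta_2}[\calE]\ge1/2$. It exists by Lemma \ref{lem:fw}.
\end{itemize}
Let $\calE'=\calE(L,m+j,\eta)$. Closing at most $j$ edges of a configuration in $\calE$ leaves it in $\calE'$.

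Let $G=S_{N,H}$, let $\omega\sim\Phi_{G,\beta_3}$, and let $\gamma,\gamma',\gamma''$ be $\eps$-sprinklings. The union of these four configurations is dominated by $\Phi_{G,\beta}$. A \textit{site} is a vertex $z\in(M+1,\dots,M+1)+\frac L2\Z^d$ such that $\Lambda_M(z)\subseteq\{1,\dots,N-1\}^{d-1}\times\{1,\dots,H-1\}$. It is \textit{good} if $(\omega,\gamma,\gamma')$, recentred at $z$, is good, and \textit{bad} otherwise. For neighbouring sites we have $\Lambda_{L/2}(z)\subseteq\Lambda_L(z')$. So a path of good sites from $z$ to $z'$ yields an open path from $\Lambda_L(z)$ to $\Lambda_L(z')$.

Let $Z$ be a set of sites whose boxes $\Lambda_{3L}(z)$ are disjoint, and let $A_Z$ be the decreasing event that $\omega\notin\calE'+z$ for all $z\in Z$. Then $h_{A_Z}\ge j\sum_{z\in Z}1_{\calE+z}$. By monotonicity, $\Phi_{G,\beta_2}[\calE+z]\ge1/2$. So Theorem \ref{thm:comp} gives
\[
\Phi_{G,\beta_3}[A_Z]\le\ee^{-cj|Z|/2}\le\rho^{|Z|}.
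\]
Given $\omega$, the sites $z\in Z$ with $\omega\in\calE'+z$ are bad independently, each with probability at most $\rho$. Summing over the possible sets of such sites, we see that all the sites of $Z$ are bad with probability at most $(2\rho)^{|Z|}$. Any $n$ sites include $13^{-d}n$ sites with disjoint boxes. Hence
\begin{equation}\label{eq:peierls}
\Pro[\text{$n$ given sites are all bad}]\le(2\rho)^{13^{-d}n}.
\end{equation}

Suppose that $d\ge3$ and take $H=2M+2$. We may assume that $N$ is large, since the probabilities in the theorem are positive for each $N$. The sites form a cubic grid of dimension $d-1\ge2$. If two sites of a two-dimensional section are not joined by good sites in that section, then for some $n\ge1$ there is a $*$-connected set of $n$ bad sites within grid distance $n$ of one of them. There are at most $C^n$ such sets, with $C$ universal. By \eqref{eq:peierls}, this has probability at most $1/(2d)$ if $\rho$ is small. Changing one coordinate at a time, we find that any two sites are joined by good sites with probability at least $1/2$.

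Now any $x,y\in G$ are within distance $2M$ of sites $z,z'$. Independently of the above, $\gamma''$ contains all the edges of $G$ in $\Lambda_{2M}(z)$ and $\Lambda_{2M}(z')$ with probability at least $c_M=\eps^{2d|\Lambda_{2M}|}$. So $\Phi_{G,\beta}[x\lr y]\ge c_M/2$.

Suppose finally that $d=2$ and $H=\lfloor\sqrt N\rfloor$. Fix $k$, and take $k$ horizontal strips of sites, of height of order $\sqrt N$ and at mutual distance more than $4M$. A strip without a left-right crossing by good sites has a top-bottom $*$-crossing by bad sites. By \eqref{eq:peierls}, the probability of this tends to $0$. In each strip, $\gamma''$ extends the crossing to both sides of $G$ with probability at least $c_M$, independently of the other strips. So the lower limit of the crossing probability is at least $1-(1-c_M)^k$, and $k$ is arbitrary.
\end{proof}

\section{Some comments and some questions}\label{sec:persp}

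\paragraph{A. The dilute Ising model at low temperature.} The coarse graining of Theorem \ref{thm:cg} is the starting point of Wouts's work on phase coexistence \cite{Wou09} and on slow relaxation \cite{Wou12}. Wherever these results assume slab percolation, it is now enough to assume $\beta>\beta_c$. We do not address their other hypotheses, such as the equality $\Phi^f_\beta=\Phi^w_\beta$.

\paragraph{B. What the proof uses.} After Section \ref{sec:comp}, we never conditioned the averaged measure on part of the configuration. Apart from symmetry, monotonicity and FKG, we used Lemma \ref{lem:spr}, Theorem \ref{thm:comp} and the influence bounds \eqref{eq:inf1} and \eqref{eq:inf2}. Independence of the couplings enters all three. In particular, the proof does not cover disorder that is constant along lines, as in the space-time representation of the quantum Ising model in a random transverse field. Does some version of Theorem \ref{thm:comp} survive there?

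\paragraph{C. How thick is the slab?} Our argument gives no bound on $H$ in terms of $\beta-\beta_c$, since $M$ comes from a convergence statement without a rate. For Bernoulli percolation, a quantitative form of the Grimmett--Marstrand theorem is proved in \cite{DKT21}. Can one obtain such a bound in the presence of disorder?

\end{document}
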